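\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[left=1.2in,right=1.2in,top=1in,bottom=1in]{geometry}

\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Curr}{\mathrm{Curr}}
\newcommand{\PCurr}{\mathrm{PCurr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Mix}{\mathrm{Mix}}
\newcommand{\PMix}{\mathrm{PMix}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
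\numberwithin{equation}{section}

\begin{document}

\title{Spectral metrics and degeneration of minimal surfaces in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed surface of genus at least two and $\X$ any symmetric space of noncompact type. We determine the limits, as projective geodesic currents, of the induced metrics on equivariant minimal surfaces in $\X$. They are precisely the mixed structures made of a measured lamination and, on a complementary subsurface, the spectral metric of a point of a meromorphic Hitchin base. There is no restriction on the rank, on the representations, or on the way the conformal structures degenerate. The main estimate is a sharp topological bound for the difference between the energy of a harmonic bundle and the area of its spectral metric. As a consequence, we compactify the space of minimal surfaces over every Hitchin component.
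\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Fix a closed oriented surface $S$ of genus at least two. Bonahon \cite{Bon} recovered Thurston's compactification of the Teichm\"uller space $\mathcal T(S)$ by regarding hyperbolic metrics as geodesic currents. When $\PSL(2,\R)$ is replaced by a semisimple group $G$, a natural substitute for the hyperbolic surface is an equivariant minimal surface in the symmetric space $\X=G/K$. Labourie \cite{Lab08} showed that every Anosov representation has one. The induced metric is nonpositively curved, so it too defines a current, and one would like to know how these currents degenerate.

Ouyang \cite{Ouy} answered this for maximal representations into $\PSL(2,\R)\times\PSL(2,\R)$. The induced metrics embed in the space $\PCurr(S)$ of projective currents. Their limits are the mixed structures of Duchin, Leininger and Rafi \cite{DLR}, which combine the flat metric of a quadratic differential on a subsurface with a measured lamination on its complement. Ouyang and Tamburelli proved analogues for affine spheres and cubic differentials \cite{OT1}, and for maximal surfaces in $\mathbb H^{2,2}$ and quartic differentials \cite{OT2}. These results concern groups of rank two, where the surface is governed by one holomorphic differential and the limiting metrics are flat.

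In this paper $\X$ is any symmetric space of noncompact type, with its Killing metric, and $G$ is the identity component of its isometry group. A \emph{minimal surface} is a nonconstant, weakly conformal harmonic map $f:\widetilde X\to\X$, where $X\in\mathcal T(S)$, which is equivariant for some representation $\pi_1(S)\to G$. Write $g_f$ for its induced metric, $L_f$ for the current of $g_f$, and $\Ind_\X(S)$ for the set of all these metrics. The \emph{boundary} of a family of minimal surfaces is the set of limits in $\PCurr(S)$ of those sequences $L_{f_n}$ which leave every compact subset of $\Curr(S)$.

Let $\mathfrak a$ be a maximal flat, $r$ its dimension, and $W$ the Weyl group. On a Riemann surface $Y$, consider holomorphic $1$-forms $\xi$ with values in $\mathfrak a^\C$, defined up to the action of $W$, such that $\langle\xi,\xi\rangle=0$. They are parametrized by a linear subspace $\B(Y)$ of the Hitchin base. Each $a\in\B(Y)$ has a \emph{spectral metric} $m_a=2|\xi|^2$, the induced metric of the multivalued minimal surface $2\operatorname{Re}\int\xi$ in the Euclidean space $\mathfrak a$. A \emph{$W$-mixed structure} consists of a finite area spectral metric on a subsurface of $S$, whose ends are viewed as punctures, and a measured lamination in the complement. These structures define a set $\Mix_W(S)$ of currents which depends only on the reflection group $W$. The Higgs field of a minimal surface $f$ determines a point $a(f)\in\B(X)$. Our main result is as follows.

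\begin{thmx}\label{A}
For every symmetric space $\X$ of noncompact type, the boundary of $\Ind_\X(S)$ is $\PMix_W(S)$. If $r\geq2$, the same holds for any family of minimal surfaces in which every nonzero $a\in\B(X)$ occurs as some $a(f)$, for every $X\in\mathcal T(S)$.
\end{thmx}

In rank one, $\PMix_W(S)$ is the Thurston boundary. In rank two, the spectral metrics are the flat metrics of differentials of degree $2$, $3$, $4$ or $6$, and $\X=\mathbb H^2\times\mathbb H^2$ gives Ouyang's description of the boundary. From rank three on, spectral metrics need not be flat. For instance, the metric of any closed minimal surface of the same genus as $S$ in a flat $r$-torus is a boundary point.

The analytic input is the following inequality, whose constant is independent of the Riemann surface and of the Higgs bundle.

\begin{thmx}\label{B}
Let $(E,\phi,h)$ be a harmonic bundle of rank $N$ on $X\in\mathcal T(S)$, and let $\omega_1,\dots,\omega_N$ be the eigenvalues of $\phi$. Then
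\[
0\;\leq\;\int_X i\tr(\phi\wedge\phi^*)-\int_X\sum_{j=1}^N i\,\omega_j\wedge\overline{\omega_j}\;\leq\;\frac{\pi}{6}(N^3-N)\,|\chi(S)|.
\]
For every $N$, the upper bound is attained by the Fuchsian point of the Hitchin section.
\end{thmx}

For harmonic diffeomorphisms between hyperbolic surfaces, this is Wolf's comparison between the energy and the norm of the Hopf differential \cite[Lemma 3.2]{Wol}. On the nilpotent cone and the other Fuchsian fibers of the Hitchin map, pointwise bounds are known; see Dai and Li \cite{DL2}.

Now let $G$ be split of rank at least two. The minimal surfaces for representations in the Hitchin component are parametrized by the vector bundle $\mathcal M(S)\to\mathcal T(S)$ with fibers $\B(X)$ \cite{Hit,Lab08}. The map from $\mathcal M(S)$ onto the Hitchin component is a bijection in rank two \cite{Lab17}, but not in general \cite{Mar,SS1}. Let $\Ind^{\mathrm{Hit}}_G(S)$ be the space of their induced metrics up to isotopy, topologized as a quotient of $\mathcal M(S)$. Let $\overline{\Curr}(S)=\Curr(S)\sqcup\PCurr(S)$ be the compactification of the cone of currents by the endpoints of its rays.

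\begin{thmx}\label{C}
Let $G$ be split of rank at least two.
\begin{enumerate}
\item $\Ind^{\mathrm{Hit}}_G(S)$ embeds in $\Curr(S)$, and its closure in $\overline{\Curr}(S)$ is $\Ind^{\mathrm{Hit}}_G(S)\sqcup\PMix_W(S)$. This gives a compactification $\mathcal M(S)\sqcup\PMix_W(S)$ on which the mapping class group acts.
\item If $G$ is $\PSL(3,\R)$, $\mathrm{PSp}(4,\R)$ or the split form of $G_2$, then $\Ind^{\mathrm{Hit}}_G(S)\cong\mathcal M(S)/\mathbb S^1$ embeds in $\PCurr(S)$, and its closure there is $\Ind^{\mathrm{Hit}}_G(S)\sqcup\PMix_W(S)$.
\end{enumerate}
\end{thmx}

Part (2) has exactly the form of Ouyang's theorem. It is close to \cite{OT1,OT2} for the first two groups, and appears to be new for $G_2$. The projective embedding does not extend to all higher Teichm\"uller spaces: it fails on a component of maximal representations into $\mathrm{Sp}(6,\R)$ (Proposition \ref{prop:counter}). We have not been able to decide whether it holds for Hitchin components of rank at least three.

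The closest earlier result in arbitrary rank is due to Sagman and Smillie \cite[Theorem E]{SS2}, extending work of Mochizuki \cite{Moc}. Along a ray of Higgs bundles on a fixed Riemann surface, they prove that the rescaled metrics converge to the spectral metric away from a critical set, with explicit rates. Theorem \ref{A} requires control across the critical set, for arbitrary sequences, and on degenerating Riemann surfaces. We obtain it from Theorem \ref{B} and subharmonicity. The plan of comparing the induced metric with a smaller singular metric of nearly the same area, and then detecting the lamination by its self-intersection, is taken from \cite{Ouy}. Producing laminations from thin cylinders goes back to \cite{DLR}, and decompositions of currents along curves of length zero are studied in \cite{DLR,BIPP1}. Compactifications that record the length spectra of the representations themselves are a different matter, which we do not treat; see \cite{BIPP2,MOT,Par,Rei}.

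\section{Geometric preliminaries}

\subsection{Harmonic bundles}
Write $\K$ for the canonical bundle and $\Delta=\partial_z\partial_{\bar z}$. A \emph{harmonic bundle} is a holomorphic bundle $E$ with a holomorphic map $\phi:E\to E\otimes\K$ and a Hermitian metric $h$ whose curvature is $-[\phi,\phi^*]$. In particular $\deg E=0$. Locally $\phi=\varphi\,dz$. We put $|\varphi|^2=\tr(\varphi\varphi^*)$, so that $i\tr(\phi\wedge\phi^*)=2|\varphi|^2\,dx\,dy$.

We use two standard facts. First, $\log|\varphi|^2$ is subharmonic \cite[p.~729]{Sim90}, and hence so is $|\varphi|^2$. Second, let $E'$ be a $\phi$-invariant holomorphic subbundle, and $\varphi'$ the block of $\varphi$ mapping $E'^\perp$ to $E'$. The Chern--Weil formula \cite[Lemma 3.2]{Sim88} gives
\begin{equation}\label{eq:CW}
\int 2|\varphi'|^2\,dx\,dy\leq-2\pi\deg E',
\end{equation}
with equality if $E'^\perp$ is holomorphic. We also use the elementary inequality
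\begin{equation}\label{eq:logsum}
\Delta\log\sum e_j\;\geq\;\frac{\sum e_j\,\Delta\log e_j}{\sum e_j}
\end{equation}
for positive functions $e_j$.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. For a minimal surface $f$, the form $\partial f$ is holomorphic with values in a bundle with fiber $\mathfrak p^\C$. Then $\phi=\ad\partial f$ is the Higgs field of a harmonic bundle of rank $\dim G$, and $g_f=2|\varphi|^2|dz|^2$.

\subsection{Spectral metrics}
By Chevalley's theorem, $\C[\mathfrak p^\C]^K\cong\C[\mathfrak a^\C]^W$ is freely generated by homogeneous polynomials $p=(p_1,\dots,p_r)$ of degrees $d_j\geq2$. We take $p_1$ to be the Killing form. Put $t\cdot x=(t^{d_j}x_j)_j$ for $x\in\C^r$, and define $\nu:\C^r\to[0,\infty)$ by
\[
\nu(p(\xi))=\sqrt2\,|\xi|,\qquad \xi\in\mathfrak a^\C.
\]
The endomorphism $\ad\xi$ is normal, so $|\xi|^2$ is the sum of the squared moduli of its eigenvalues. The coefficients of its characteristic polynomial are polynomials in $p(\xi)$, and roots depend H\"older continuously on coefficients. Hence $\nu$ is $\kappa$-H\"older on bounded sets, for some $\kappa\in(0,1]$. Moreover $\nu(t\cdot x)=|t|\nu(x)$, and $\nu$ vanishes only at $0$. Thus $\nu(x)\asymp\max_j|x_j|^{1/d_j}$.

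Let $Y$ be a Riemann surface of finite type. Define $\B(Y)$ to be the space of tuples $a=(a_1,\dots,a_r)$ with $a_1=0$, where $a_j$ is a holomorphic $d_j$-differential with poles of order less than $d_j$ at the punctures. If locally $a_j=\alpha_j\,dz^{d_j}$, set
\[
m_a=\nu(\alpha)^2|dz|^2 .
\]
This is a continuous conformal metric, with finitely many zeros on each component where $a\not\equiv0$. The condition on the poles is equivalent to finiteness of its area.

A minimal surface has invariants $a(f)=p(\partial f)\in\B(X)$. The characteristic polynomial of $\ad$ is $K$-invariant, so
\begin{equation}\label{eq:eig}
m_{a(f)}=2\sum_j|\omega_j|^2,
\end{equation}
where the $\omega_j$ are the eigenvalues of $\phi=\ad\partial f$. Conversely, the Hitchin map of a real semisimple group has a section \cite{Hit,GPR}. By the nonabelian Hodge correspondence, every nonzero $a\in\B(X)$ is therefore $a(f)$ for some minimal surface $f$ in $\X$.

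\subsection{Geodesic currents}
Fix an auxiliary hyperbolic metric $\sigma$ on $S$ and a filling closed curve $\gamma_0$. A \emph{current} is a $\pi_1(S)$-invariant Radon measure on the set of geodesics of $\widetilde S$. We write $\ell_h(\gamma)$ for the infimum of the $h$-lengths of curves freely homotopic to $\gamma$. The following facts are due to Bonahon \cite{Bon} and Otal \cite{Ota}.

The intersection form $i$ is continuous and bilinear, and weighted closed curves are dense in $\Curr(S)$. The number $i(\mu,\gamma)$ is the mass of a fundamental domain for $\langle\gamma\rangle$ in the set of geodesics crossing the axis of $\gamma$. The sets $\{\mu: i(\mu,\gamma_0)\leq M\}$ are compact, and a current is determined by its \emph{length spectrum} $\gamma\mapsto i(\mu,\gamma)$. Hence currents converge as soon as their length spectra converge pointwise. A current $\mu$ is a measured lamination exactly when $i(\mu,\mu)=0$. Finally, a negatively curved metric $h$ has a current $L_h$ with
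\begin{equation}\label{eq:liouville}
i(L_h,\gamma)=\ell_h(\gamma),\qquad i(L_h,L_h)=\tfrac\pi2\Area(h).
\end{equation}

A sequence $\mu_n\in\Curr(S)$ converges in $\overline{\Curr}(S)$ to $[\mu]\in\PCurr(S)$ when $t_n\mu_n\to\mu$ for some $t_n\to0$.

\subsection{Degenerating Riemann surfaces}
Let $C$ be a multicurve, possibly empty, and $Z$ a complex structure on $S\setminus C$ whose ends are punctures. At the two punctures belonging to $c\in C$, choose coordinates $z,z'$ on disjoint closed unit discs. The \emph{depth} of a point of such a disc is $\delta=-\log|z|$. Plumbing with a parameter $t$, where $|t|=e^{-2T}$, replaces the two discs by the \emph{neck} $zz'=t$. In the coordinate $\zeta=s+i\theta=-T-\log z$, the neck is the cylinder $|s|\leq T$ and the depth is $\delta=T-|s|$. We need two standard facts about the Deligne--Mumford compactification; see \cite{HK}.

\begin{enumerate}
\item[(D1)] Any sequence $X_n\in\mathcal T(S)$ has a subsequence for which there are $C$ and $Z$ with the following property. Up to marking, $X_n$ is obtained by plumbing, with parameters tending to $0$, from complex structures $Z_n\to Z$ that agree with $Z$ on the discs. There are thus diffeomorphisms $\psi_n:S\to X_n$ which restrict to the natural inclusion on any given compact subset of $Z$ for large $n$. Each point of $Z$ has a chart that is a smooth limit of charts of $Z_n$.
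\item[(D2)] Let $d\geq2$, and choose numbers $x_c\in\C$ for $c\in C$. There is a holomorphic $d$-differential on $Z$ equal to $(x_c+o(1))\,d\zeta^d$ at both punctures belonging to each $c$. Any such differential extends holomorphically to the family obtained by plumbing all of $C$ with one parameter $t$. In the neck of $c$ the extension is $F(z,z')\,d\zeta^d$, where $F$ is bounded and holomorphic and $F(0,0)=x_c$.
\end{enumerate}
Both assertions of (D2) follow from Riemann--Roch, which gives the vanishing of the relevant groups $H^1$.

\subsection{Mixed structures}
Let $S'$ be a union of components of the complement of a geodesic multicurve; we allow $S'=\emptyset$ and $S'=S$. Let $Y$ be a complex structure on $S'$ whose ends are punctures. Let $a\in\B(Y)$ be nonzero on each component.

On a component $P$ of the preimage of $S'$ in $\widetilde S$, the metric $m_a$ induces a path metric $d$. Each boundary geodesic $b$ of $P$ corresponds to a lift $H_b^R\subset P$ of the region of depth greater than $R$ at a puncture. In that region $\sqrt{m_a}=O(e^{-\kappa\delta})|d\zeta|$. Two points of $H_b^R$ can be joined by moving radially to a great depth and turning there, so $H_b^R$ has diameter $O(e^{-\kappa R})$. These sets therefore shrink to a point of the completion of $P$, which we also call $b$. Different boundary geodesics give different points, and none lies in $P$.

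For a closed curve $\gamma$, define $\ell_a(\gamma)$ as follows.
\begin{itemize}
\item If $\gamma$ is homotopic into $S'$, it is the infimum of the $m_a$-lengths of its representatives in $S'$. In particular it vanishes on the curves of $\partial S'$.
\item If the geodesic $\gamma$ crosses $\partial S'$, each arc of $\gamma\cap S'$ lifts to an arc joining two boundary geodesics $b,b'$ of some $P$. Then $\ell_a(\gamma)$ is the sum of the distances $d(b,b')$ over these arcs.
\item Otherwise $\ell_a(\gamma)=0$.
\end{itemize}
Corollary \ref{cor:realize} will show that $\ell_a$ is the length spectrum of a current $L_a$.

\begin{defn}
A \emph{$W$-mixed structure} is a triple $(Y,a,\lambda)$, where $Y$ and $a$ are as above and $\lambda$ is a measured lamination supported in $S\setminus S'$. The lamination may give weight to $\partial S'$. The set of currents $L_a+\lambda$ is $\Mix_W(S)$, and the set of projective classes of its nonzero elements is $\PMix_W(S)$.
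\end{defn}

\section{Minimal surfaces and spectral metrics}

In this section we compare the induced metric with the spectral metric. The idea is that the non-normal part of a Higgs field is controlled by the degrees of invariant subbundles, and that kernels and images supply two invariant filtrations whose degrees can be estimated together.

\begin{proof}[Proof of Theorem \ref{B}]
Choose a connected branched cover $\widehat X\to X$, of degree $D$, over which the characteristic polynomial of $\phi$ splits. Let $L$ be the pullback of $\K$, so that $\deg L=D|\chi(S)|$. The eigenvalues $\omega_j$ are holomorphic sections of $L$. We pull back the harmonic bundle and keep the same notation. For $0\leq k\leq N$ put
\[
P_k=(\phi-\omega_1)\cdots(\phi-\omega_k):E\longrightarrow E\otimes L^k .
\]
Let $F_k\subset E$ be the subbundle that agrees generically with the kernel of $P_k$. Let $I_k\subset E$ be the subbundle such that $I_k\otimes L^k$ agrees generically with the image. These subbundles are $\phi$-invariant, and
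\[
0=F_0\subset\dots\subset F_N=E,\qquad E=I_0\supset\dots\supset I_N=0 .
\]
On $F_k/F_{k-1}$ and on $I_{k-1}/I_k$ the field $\phi$ acts as the scalar $\omega_k$.

Split either filtration orthogonally. Then $\varphi$ is block triangular with scalar diagonal blocks. The integrand in the theorem is therefore $2\,dx\,dy$ times the sum of the squared norms of the off-diagonal blocks, and in particular it is nonnegative. Each off-diagonal block is part of the block $\varphi'$ of at least one step of the filtration. If $\mathcal D$ denotes the difference of integrals in the theorem, then \eqref{eq:CW} on $\widehat X$ gives
\begin{equation}\label{eq:two}
D\,\mathcal D\leq-2\pi\sum_{k=1}^{N-1}\deg F_k,\qquad D\,\mathcal D\leq-2\pi\sum_{k=1}^{N-1}\deg I_k .
\end{equation}

Triangularizing $\phi$ at a point with the eigenvalues in the given order shows that $P_k$ has rank at most $N-k$. It induces a generically bijective map $E/F_k\to I_k\otimes L^k$. Comparing degrees, and using $\deg E=0$, we get
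\[
-\deg F_k-\deg I_k\leq k(N-k)\deg L .
\]
Add the two inequalities \eqref{eq:two}. Since $\sum_k k(N-k)=(N^3-N)/6$, the upper bound follows.

The Fuchsian bundle is the orthogonal holomorphic sum of the lines $\K^{(N+1-2j)/2}$, and $\phi$ maps each line to the next. Here the $\omega_j$ vanish, we may take $\widehat X=X$, and $\deg F_k=-\frac12k(N-k)|\chi(S)|$. Equality holds in \eqref{eq:CW}, and each nonzero entry of $\varphi$ is counted exactly once. So the bound is attained.
\end{proof}

Together with \eqref{eq:eig}, this gives the following.

\begin{cor}\label{cor:area}
Every minimal surface satisfies $g_f\geq m_{a(f)}$ and
\[
\Area(g_f)-\Area(m_{a(f)})\leq M_0,
\]
where $M_0$ depends only on $\dim G$ and $\chi(S)$.
\end{cor}

We also record that a spectral metric is nearly a flat cylinder in the middle of a neck.

\begin{lem}\label{lem:neck}
Let $\alpha$ be a holomorphic map from a neck to $\C^r$ with $|\alpha|\leq M$ on the boundary. Let $\alpha^0$ be its mean over a circle $s=\mathrm{const}$. Then
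\[
\nu(\alpha(\zeta))=\nu(\alpha^0)+O(e^{-\kappa\delta}),
\]
with an implied constant that depends on $M$ but not on $T$.
\end{lem}

\begin{proof}
The $k$th Fourier coefficient of $\alpha$ on the circle $s=0$ is at most $Me^{-|k|T}$ in norm. Summing over $k\neq0$ when $\delta\geq1$, and using the maximum principle otherwise, gives $\alpha-\alpha^0=O(e^{-\delta})$. Now use the H\"older continuity of $\nu$.
\end{proof}

\section{Embedding of the induced metrics}

In this section we realize the induced metrics as currents. We then study the resulting map on Hitchin components, first in any rank and then in rank two.

\begin{prop}
For every minimal surface $f$ there is a current $L_f$ satisfying \eqref{eq:liouville} with $h=g_f$.
\end{prop}

\begin{proof}
Let $\sigma_X$ be the hyperbolic metric of $X$. By \eqref{eq:logsum} and the subharmonicity of $\log|\varphi|^2$, the smooth metric $g_f+\epsilon\sigma_X$ is negatively curved. As $\epsilon\to0$, its length spectrum and area decrease to those of $g_f$. So its currents converge, and \eqref{eq:liouville} passes to the limit.
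\end{proof}

\begin{prop}\label{prop:proper}
For split $G$, the map $f\mapsto L_f$ from $\mathcal M(S)$ to $\Curr(S)$ is continuous and proper. It induces an embedding of $\Ind^{\mathrm{Hit}}_G(S)$ with closed image.
\end{prop}

\begin{proof}
Continuity follows from the continuous dependence of the harmonic metric on $(X,a)$.

Suppose $L_{f_n}\to\mu$, and let $\rho_n$ be the representations. The translation length of $\rho_n(\gamma)$ is at most $i(L_{f_n},\gamma)$, so it is bounded for each $\gamma$. Hence a subsequence of $[\rho_n]$ converges in the character variety \cite{Par}, necessarily to a Hitchin representation $\rho$. Such representations are Anosov, so the translation length of $\rho(\gamma)$ is at least $c\,\ell_\sigma(\gamma)$ for some $c>0$ \cite{Lab08,GW12}. Thus $i(\mu,\cdot)\geq c\,i(L_\sigma,\cdot)$ on closed curves, and by density on all currents. By compactness of $\PCurr(S)$, we have $\ell_{g_{f_n}}\geq\frac c2\ell_\sigma$ for large $n$.

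The areas are bounded by \eqref{eq:liouville}. So for simple closed curves $\gamma$ the extremal lengths satisfy
\[
\Ext_{X_n}(\gamma)\geq\frac{\ell_{g_{f_n}}(\gamma)^2}{\Area(g_{f_n})}\geq c'\,\ell_\sigma(\gamma)^2\geq c''\Ext_\sigma(\gamma).
\]
By Kerckhoff's formula for the Teichm\"uller distance \cite{Ker}, the sequence $X_n$ is bounded. The areas of the metrics $m_{a(f_n)}$ are bounded too, so $f_n$ subconverges in $\mathcal M(S)$. This proves properness.

A Higgs field in the Hitchin section vanishes nowhere, so the metrics $g_f$ are smooth and nonpositively curved. Such metrics are determined up to isotopy by their length spectra \cite{CFF}. The induced map on $\Ind^{\mathrm{Hit}}_G(S)$ is therefore injective, continuous and closed.
\end{proof}

For the next two statements, $G$ is $\PSL(3,\R)$, $\mathrm{PSp}(4,\R)$ or split $G_2$. Then $\B(X)$ consists of the differentials $q$ of degree $3$, $4$ or $6$, and the Higgs bundles are cyclic \cite{Bar,Lab17}. Let $\alpha_1,\alpha_2$ be the simple roots and $\alpha_0$ the lowest root, with long roots of squared length $2$. Let $U_j$ be the squared norm of the component of the Higgs field along $\alpha_j$, suitably scaled. Then $U_1,U_2>0$, while $U_0$ vanishes exactly where $q$ does. Up to constants depending only on $G$, the metric $g_f$ is $e|dz|^2$ with $e=U_0+U_1+U_2$, and $|q|^2$ is a monomial in the $U_j$. Hitchin's equations become
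\[
\Delta\log U_j=\sum_k(\alpha_j,\alpha_k)U_k .
\]

For $\mathrm{PSp}(4,\R)$ and $G_2$, let $\alpha_1$ be the simple root adjacent to $\alpha_0$, and put $(u,v,w)=(U_1,U_2,U_0)$. Then
\begin{equation}\label{eq:toda}
\Delta\log u=Au-v-w,\qquad\Delta\log v=Bv-u,\qquad\Delta\log w=2w-u,
\end{equation}
where $(A,B)$ is $(1,2)$ or $(2,\frac23)$ respectively. In both cases $A=\frac12+\frac1B$. For $\PSL(3,\R)$ we have $U_1=U_2$, by the maximum principle applied to $U_1/U_2$. The first and last equations of \eqref{eq:toda} then hold with $(u,v,w)=(2U_1,0,U_0)$ and $A=\frac12$, and statements involving $B$ are to be omitted.

Inequalities of the following kind appear in \cite{DL1,OT2}.

\begin{lem}\label{lem:toda}
We have $v+w<Au$ and $u\leq Bv$. The metric $g_f$ is negatively curved.
\end{lem}

\begin{proof}
Where $v+w>0$, inequality \eqref{eq:logsum} and Cauchy--Schwarz give
\[
\Delta\log(v+w)\geq\frac{Bv^2+2w^2}{v+w}-u\geq\frac{v+w}{A}-u .
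\]
So the function $F=\log\frac{v+w}{Au}$ satisfies $\Delta F\geq(1+A)u(e^F-1)$. Evaluating at a maximum shows $F\leq0$. By the strong maximum principle, either $F<0$ or $F\equiv0$. In the second case $u|dz|^2$ would be a smooth flat metric on $S$, which is impossible.

At a minimum of $v/u$ we have $0\leq(Bv-u)-(Au-v-w)\leq Bv-u$. Hence $u\leq Bv$ everywhere.

Finally, \eqref{eq:logsum} gives $\Delta\log e\geq|\sum U_j\alpha_j|^2/e$. This is positive, because $(\alpha_1,\sum U_j\alpha_j)=Au-v-w>0$.
\end{proof}

The next argument extends the one used in \cite{Ouy} for a single equation.

\begin{prop}\label{prop:scale}
Let $q,q'\in\B(X)$ have induced metrics with $e=ce'$ for a constant $c$. Then $c=1$ and $|q|=|q'|$.
\end{prop}

\begin{proof}
We may assume $c\geq1$. The first equation in \eqref{eq:toda} reads $\Delta\log u=(1+A)u-e$. At a maximum of $u/u'$, Lemma \ref{lem:toda} gives
\[
(1+A)(u-u')\leq(c-1)e'\leq(c-1)(1+A)u',
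\]
and the last inequality is strict if $c>1$. So $u\leq cu'$ everywhere, strictly if $c>1$. At a maximum of $v/v'$,
\[
B(v-v')\leq u-u'\leq(c-1)u'\leq(c-1)Bv',
\]
so $v\leq cv'$ everywhere. If $c>1$, then at a zero of $q$ we get $e=u+v<c(u'+v')\leq ce'$, a contradiction. Thus $c=1$. By symmetry $u=u'$ and $v=v'$. Hence $w=w'$ and $|q|=|q'|$.
\end{proof}

In general the scale cannot be recovered from the projective class.

\begin{prop}\label{prop:counter}
Some component of the space of maximal representations into $\mathrm{Sp}(6,\R)$ carries two minimal surfaces with $g_{f_1}=\frac{11}{3}g_{f_2}$.
\end{prop}

\begin{proof}
Let $j$ be a Fuchsian representation into $\mathrm{SL}(2,\R)$, and $\tau_k$ the irreducible representation of $\mathrm{SL}(2,\R)$ of dimension $k$. For suitable symplectic forms, $\rho_1=(\tau_4\oplus\tau_2)\circ j$ is maximal. It is reducible, so it is not Hitchin. By Guichard and Wienhard \cite{GW10}, every maximal representation into $\mathrm{Sp}(6,\R)$ that is not Hitchin can be deformed to a twisted diagonal one, $\rho_2=j'\otimes\Theta$, with $j'$ Fuchsian and $\Theta:\pi_1(S)\to\mathrm O(3)$. Deforming $j'$, we may assume that $j$ and $j'$ give the same point of $\mathcal T(S)$.

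Each $\rho_k$ preserves a totally geodesic disc, whose induced metric is a multiple of this hyperbolic metric. The multiple is proportional to the trace of the square of the image of $\mathrm{diag}(1,-1)\in\mathfrak{sl}(2,\R)$. These traces are $22$ and $6$.
\end{proof}

\section{Compactification of the induced metrics}

In this section we prove Theorem \ref{A}. We first show that rescaled induced metrics converge locally to spectral metrics, and deduce convergence of lengths. Next we produce every mixed structure as a limit. We then show that the part of a current lying in $S'$ is determined by the closed curves in $S'$. The theorem is proved at the end of the section by comparing areas.

\subsection{Spectral metrics as limits}

\begin{prop}\label{prop:local}
Let $f_n$ be minimal surfaces on $X_n$, let $t_n\to0$, and suppose the metrics $g_n=t_n^2g_{f_n}$ have bounded area. Pass to a subsequence as in \textup{(D1)}. After passing to a further subsequence, $t_n\cdot a(f_n)$ converges to some $a\in\B(Z)$, and $\psi_n^*g_n\to m_a$, both uniformly on compact subsets of $Z$.
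\end{prop}

\begin{proof}
Work in converging charts, and let $e_n$ and $\mathsf m_n$ be the densities of $g_n$ and $t_n^2m_{a(f_n)}$. The functions $e_n$ are subharmonic with bounded integral, so they are locally bounded. Since $\mathsf m_n\leq e_n$, the differentials $t_n\cdot a(f_n)$ are locally bounded too. By Montel's theorem they subconverge to some $a$, and $\mathsf m_n$ converges locally uniformly to the density of $m_a$. By Fatou's lemma $m_a$ has finite area, so $a\in\B(Z)$.

The mean value inequality on a disc $D_\varrho(z)$ and Corollary \ref{cor:area} give
\[
\mathsf m_n(z)\leq e_n(z)\leq\sup_{D_\varrho(z)}\mathsf m_n+\frac{M_0t_n^2}{\pi\varrho^2}.
\]
Let $n\to\infty$ and then $\varrho\to0$.
\end{proof}

Note that the convergence holds at the zeros of $m_a$, and at points where eigenvalues collide.

\begin{lem}\label{lem:length}
Let $S'$, $Y$ and $a$ be as in a mixed structure. Let $h_n$ be continuous positive semidefinite metrics on $S$ which converge to $m_a$ uniformly on compact subsets of $S'$. Let $\gamma$ be a closed curve.
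\begin{enumerate}
\item For every $\epsilon>0$ there is a compact set $\Omega\subset S'$ such that, for large $n$, every representative of $\gamma$ has $h_n$-length at least $\ell_a(\gamma)-\epsilon$ inside $\Omega$.
\item If $\gamma$ is homotopic into $S'$, then $\ell_{h_n}(\gamma)\to\ell_a(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
Obtain $\Omega$ from $S'$ by removing neighborhoods of the punctures and of the zeros of $m_a$ whose lifts have diameter less than a small number $\epsilon'$. For large $n$ we have $\sqrt{h_n}\geq(1-\epsilon')\sqrt{m_a}$ on $\Omega$.

Fix a lift $P$ of a component of $S'$. Let $\pi$ be the map from $\widetilde S$ to the completion of $P$ which is the identity on $P$, and which sends the closed half-plane behind each boundary geodesic $b$ to the point $b$. Call the components of $\widetilde S\setminus(\widetilde\Omega\cap P)$ \emph{holes}. The image of a hole under $\pi$ has diameter at most $\epsilon'$. An arc in $\widetilde\Omega\cap P$ joining two different holes crosses a lift of a fixed compact collar on which $m_a$ is nondegenerate. Its length is therefore at least some $\delta_0>0$ independent of $\epsilon'$.

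Given a path from $x$ to $y$, delete the portion between its first and last visits to the closure of the first hole it meets, and repeat with the rest of the path. What remains is a family of arcs in $\widetilde\Omega\cap P$, of total $m_a$-length $\Lambda$ say. There were at most $1+\Lambda/\delta_0$ deletions, so
\begin{equation}\label{eq:holes}
d(\pi x,\pi y)\leq\Lambda+\epsilon'(1+\Lambda/\delta_0).
\end{equation}

If $\gamma$ stabilizes $P$, apply \eqref{eq:holes} to one period of a lifted representative, using $\ell_a(\gamma)\leq d(\pi x,\gamma\pi x)$. If $\gamma$ crosses $\partial S'$, a lifted representative meets each lift of $\partial S'$ that the axis crosses. The first times at which it does so are periodic and occur in the same order as along the axis. Apply \eqref{eq:holes} between consecutive such times, and sum over a period. In both cases (1) follows when $\epsilon'$ is small. In the remaining case $\ell_a(\gamma)=0$.

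For (2), the upper bound is obtained by measuring a fixed, nearly minimizing representative in $S'$.
\end{proof}

\subsection{Every mixed structure is a limit}

\begin{prop}\label{prop:plumb}
Let $r\geq2$, and let $(Y,a,\lambda)$ be a nonzero mixed structure in which $\lambda$ is a weighted multicurve. There are $X_t\in\mathcal T(S)$ and nonzero $a^t\in\B(X_t)$ such that, as $t\to0$,
\[
\ell_{a^t}(\gamma)\to\ell_a(\gamma)+i(\lambda,\gamma)\ \text{ for all }\gamma,\qquad\Area(m_{a^t})\to\Area(m_a).
\]
\end{prop}

\begin{proof}
Let $C$ be the union of $\partial S'$ and the support of $\lambda$, and write $\lambda=\sum_{c\in C}w_cc$ with $w_c\geq0$. Extend $Y$ to a complex structure $Z$ on $S\setminus C$ whose ends are punctures, and extend $a$ by zero. Let $X_t$ be obtained by plumbing with $t=e^{-2T}>0$. Mark $X_t$ by a map that is the inclusion on a large compact subset of $Z$, sends $C$ to the middle circles of the necks, and preserves the angular coordinates.

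By (D2), extend each $a_j$ to a family $a_j(t)$, with $a_1(t)=0$. For each $c$, also choose a family $q_c(t)$ of $d_r$-differentials with $x_c=1$ and $x_{c'}=0$ for $c'\neq c$. Define $\epsilon_c\geq0$ by $\nu(0,\dots,0,\epsilon_c)=w_c/2T$, and put
\[
a^t=\Bigl(0,\,a_2(t),\dots,a_{r-1}(t),\ a_r(t)+\sum_c\epsilon_cq_c(t)\Bigr).
\]
Since $\epsilon_c\to0$, the metrics $m_{a^t}$ converge to $m_a$ on compact subsets of $Z$. The mean of a bounded holomorphic function $F(z,z')$ over a circle in $zz'=t$ is $F(0,0)+O(t)$. So the mean of $a^t$ in the neck of $c$ is $(0,\dots,0,\epsilon_c)+O(t)$. By Lemma \ref{lem:neck}, in that neck
\begin{equation}\label{eq:cyl}
\sqrt{m_{a^t}}=\Bigl(\frac{w_c}{2T}+O(e^{-\kappa\delta})\Bigr)|d\zeta| .
\end{equation}
The region of depth at least $R$ has area $O(1/T+e^{-2\kappa R})$. This proves the convergence of areas.

Every representative of $\gamma$ crosses that region at least $i(\gamma,c)$ times. By \eqref{eq:cyl}, each crossing has length at least $w_c(1-R/T)-O(e^{-\kappa R})$. For large $R$ these regions are disjoint from the set $\Omega$ of Lemma \ref{lem:length}. Therefore
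\[
\liminf_{t\to0}\ell_{a^t}(\gamma)\geq\ell_a(\gamma)+i(\lambda,\gamma).
\]

Conversely, given $\epsilon>0$, represent $\gamma$ by a curve of $m_a$-length at most $\ell_a(\gamma)+\epsilon$ that crosses each $c$ exactly $i(\gamma,c)$ times. We may arrange that beyond some depth $R$ it consists of radial arcs and of arcs along $C$. In $X_t$, the arcs along $C$ have length $O(1/T)$. The radial arcs contribute at most $w_c+O(e^{-\kappa R})$ for each crossing of $c$. On the rest of the curve the lengths converge. Since $R$ may be increased, this gives the opposite inequality for the upper limit.

The limiting length spectrum is not zero, so $a^t\neq0$ for small $t$.
\end{proof}

\begin{cor}\label{cor:realize}
The function $\ell_a$ is the length spectrum of a current $L_a$, and
\begin{equation}\label{eq:self}
i(L_a,L_a)=\tfrac\pi2\Area(m_a).
\end{equation}
Every point of $\PMix_W(S)$ is in the boundary of $\Ind_\X(S)$. If $r\geq2$, it is in the boundary of every family as in Theorem \ref{A}.
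\end{cor}

\begin{proof}
Suppose $r\geq2$, and let $\mathcal F$ be such a family. The family of all minimal surfaces is one example. Let $\mathcal L$ be the set of limits of sequences $t_nL_{f_n}$ with $f_n\in\mathcal F$ and $t_n\to0$. By a diagonal argument, $\mathcal L$ is closed in $\Curr(S)$.

First let $S'=S$. Choose $f_n\in\mathcal F$ on $X=Y$ with $a(f_n)=n\cdot a$. By Corollary \ref{cor:area}, the area of $n^{-2}g_{f_n}$ tends to that of $m_a$. By Proposition \ref{prop:local} and Lemma \ref{lem:length}, its length spectrum tends to $\ell_a$. Hence $L_a$ exists, lies in $\mathcal L$, and satisfies \eqref{eq:self}.

For general $S'$, Proposition \ref{prop:plumb} with $\lambda=0$ gives the same three conclusions. It then gives $L_a+\lambda\in\mathcal L$ for every weighted multicurve $\lambda$ in $S\setminus S'$. These multicurves are dense among the measured laminations in $S\setminus S'$, so $\Mix_W(S)\subset\mathcal L$.

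If $r=1$, then $\B(Y)=0$, so $S'=\emptyset$ and mixed structures are measured laminations. They are limits of Fuchsian surfaces in a totally geodesic plane of $\X$, by \cite{Bon}.
\end{proof}

\subsection{Mixed structures as limits}
The next proposition controls the curves that cross $\partial S'$. Their lengths cannot be read off from local convergence, since the markings may twist arbitrarily in the necks.

\begin{prop}\label{prop:arcs}
Let $S'$, $Y$ and $a$ be as in a mixed structure. Let $\mu$ be a current with $i(\mu,\gamma)=\ell_a(\gamma)$ for every closed curve $\gamma$ homotopic into $S'$. Then $\mu=L_a+\mu''$, where $\mu''$ is a current supported in $S\setminus S'$ and $i(L_a,\mu'')=0$.
\end{prop}

\begin{proof}
We have $i(\mu,\partial S')=0$, so almost every geodesic either lies in the preimage of $S'$ or is disjoint from it. Write $\mu=\mu'+\mu''$ accordingly. Then $i(\mu',\mu'')=0$, and it suffices to show that $\mu'$ has length spectrum $\ell_a$. This is clear on curves that do not cross $\partial S'$.

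For distinct boundary geodesics $b,b'$ of a lift $P$, let $\mu(b,b')$ be the mass of the geodesics in $P$ that separate $b$ from $b'$. If $\gamma$ crosses $\partial S'$, then $i(\mu',\gamma)$ is the sum of these masses over the arcs of $\gamma\cap S'$. So we must prove $\mu(b,b')=d(b,b')$.

Let $c$ and $c'$ generate the stabilizers of $b$ and $b'$, and put $\gamma_k=c^kc'^k$. This element stabilizes $P$, so $i(\mu',\gamma_k)=\ell_a(\gamma_k)$. We compute the limit of each side as $k\to\infty$ through multiples of $3$.

\smallskip
\emph{Step 1: $i(\mu',\gamma_k)\to2\mu(b,b')$.}
One period of $\gamma_k$ is given by a path that goes from $b'$ to $b$, runs along $b$, goes from $b$ to $c^kb'=\gamma_kb'$, and runs along $c^kb'$. Only the two transverse pieces meet geodesics carrying $\mu'$. Taking them to be geodesic gives $i(\mu',\gamma_k)\leq2\mu(b,b')$.

The geodesics that share exactly one endpoint with $b$ have mass zero. Indeed, a fundamental domain for $\langle c\rangle$ in this set has infinitely many disjoint translates in a compact set. The same holds for $b'$. So $\mu(b,b')$ is the supremum of $\mu(Q)$ over compact sets $Q$ of geodesics in $P$ which separate $b$ from $b'$ and are asymptotic to neither.

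Fix such a $Q$. Choose disjoint closed intervals $U,U'$ of the circle at infinity which are neighborhoods of the closed arcs behind $b$ and $b'$, and which miss the endpoints of $Q$. For large $k$, all nontrivial powers of $c^k$ map the complement of $U$ into $U$, and likewise for $c'^k$ and $U'$. By the ping-pong argument, $\langle c^k,c'^k\rangle$ is free and the translates of $Q$ under it are pairwise disjoint. Moreover, the axes of $c^kc'^k$ and $c'^kc^k$ both join $U$ to $U'$. So the geodesics of $Q$ and of $c^kQ$ all cross the axis of $\gamma_k$. Hence $i(\mu',\gamma_k)\geq2\mu(Q)$.

\smallskip
\emph{Step 2: $\ell_a(\gamma_k)\to2D$, where $D=d(b,b')$.}
We have $\ell_a(\gamma_k)\leq d(b',c^kb')\leq2D$ by the triangle inequality through $b$.

For the lower bound, uniformize $P$, so that $c$ and $c'$ become parabolic with fixed points $b$ and $b'$. Let $\beta$ be the hyperbolic geodesic joining these points, and write $k=3j$. Let $V$ be the wedge with vertex $b$ between $c^j\beta$ and $c^{2j}\beta$. Let $V'$ be the wedge with vertex $b'$ between $c'^{-j}\beta$ and $c'^{-2j}\beta$.

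Normalize $b=\infty$, $b'=0$ and $c(z)=z+1$. Then $V$ is the strip $j\leq\operatorname{Re}z\leq2j$, while $V'$ and $\gamma_kV'$ lie within $O(1/j)$ of $0$ and $3j$ respectively. So for large $k$, the wedge $V$ separates $V'$ from $\gamma_kV'$. Symmetrically, $V'$ separates $\gamma_k^{-1}V$ from $V$. Thus in the chain
\[
\dots,\ \gamma_k^{-1}V,\ V',\ V,\ \gamma_kV',\ \gamma_kV,\ \dots
\]
each wedge separates the earlier ones from the later ones. Consecutive vertices are at distance $D$.

Given $\epsilon>0$, fix $R$ such that $H_b^R$ and $H_{b'}^R$ have diameter less than $\epsilon$. In the completion of $P$, the closure of $\beta\setminus H_b^R$ is compact and disjoint from its image under $c$. These two sets are therefore at some distance $\delta_1>0$. An arc that crosses $V$ and avoids $H_b^R$ has length at least $j\delta_1$, which exceeds $2D$ for large $k$. The same holds for $V'$. So each crossing of a wedge either has length at least $2D$, or passes within $\epsilon$ of the vertex.

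Let $x\in V$. A path from $x$ to $\gamma_k^nx$ crosses $2n-1$ wedges, in order, along disjoint subarcs. Between two consecutive crossings of the second kind it has length at least $D-2\epsilon$. Each crossing of the first kind accounts for the two consecutive pairs to which it belongs. Hence
\[
d(x,\gamma_k^nx)\geq(2n-2)(D-2\epsilon).
\]
For any $y\in P$ we have $n\,d(y,\gamma_ky)\geq d(x,\gamma_k^nx)-2d(x,y)$. Letting $n\to\infty$ gives $\ell_a(\gamma_k)\geq2D-4\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{cor:realize}, it remains to show that every boundary point is a mixed structure. Suppose $t_nL_{f_n}\to\mu\neq0$ with $t_n\to0$, and put $g_n=t_n^2g_{f_n}$. Then $\frac\pi2\Area(g_n)\to i(\mu,\mu)$, and $\ell_{g_n}(\gamma_0)<M$ for some $M$. Pass to a subsequence as in Proposition \ref{prop:local}, with limit $a\in\B(Z)$. Put $h_n=\psi_n^*g_n$ and $m_n=t_n^2m_{a(f_n)}$. Let $S'$ be the union of the components of $Z$ on which $a\not\equiv0$.

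\smallskip
\emph{No area is lost in the necks.}
Consider a neck of $X_n$, of length $2T_n$. The differentials $t_n\cdot a(f_n)$ are bounded on its boundary. By Lemma \ref{lem:neck}, there are constants $\nu_n\geq0$ with $\sqrt{m_n}=(\nu_n+O(e^{-\kappa\delta}))|d\zeta|$ in the neck. The filling curve $\gamma_0$ must cross the neck, and $m_n\leq g_n$. So $2T_n\nu_n\leq M+O(1)$. The region of depth at least $R$ therefore has $m_n$-area $O(1/T_n+e^{-2\kappa R})$. It follows that $\Area(m_n)\to\Area(m_a)$. By Corollary \ref{cor:area},
\begin{equation}\label{eq:noloss}
i(\mu,\mu)=\tfrac\pi2\Area(m_a).
\end{equation}
If $S'$ is empty, $\mu$ is a measured lamination and we are done.

\smallskip
\emph{The marking stabilizes on $S'$.}
Let $\gamma$ be an essential simple closed curve in $S'$, possibly peripheral. Choose a compact annulus in $S'$ with core $\gamma$, free of zeros of $m_a$. For large $n$, every arc crossing this annulus has $h_n$-length at least some $w>0$. Every representative of $\psi_n^{-1}\gamma_0$ crosses it at least $i(\gamma_0,\psi_n\gamma)$ times. Hence $i(\gamma_0,\psi_n\gamma)\leq M/w$. Since $\gamma_0$ fills, $\psi_n\gamma$ takes only finitely many values.

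Apply this to a finite set of simple closed curves that contains $\partial S'$ and fills $S'$. Along a subsequence, $\psi_1^{-1}\psi_n$ fixes each of these curves. Such mapping classes permute the components of $S\setminus\partial S'$. Those that preserve $S'$ induce only finitely many mapping classes of the punctured surface $S'$. After passing to a further subsequence and renumbering, $\psi_1^{-1}\psi_n$ thus preserves $S'$ and acts trivially on it. As $\Mix_W(S)$ is invariant under the mapping class group, we may change all markings by $\psi_1$. Then $\psi_n$ fixes the homotopy class of every closed curve in $S'$.

\smallskip
\emph{Identification of the limit.}
For every closed curve $\gamma$ in $S'$, Lemma \ref{lem:length} now gives
\[
i(\mu,\gamma)=\lim\ell_{g_n}(\gamma)=\lim\ell_{h_n}(\gamma)=\ell_a(\gamma).
\]
By Proposition \ref{prop:arcs}, $\mu=L_a+\mu''$ with $\mu''$ supported in $S\setminus S'$. By \eqref{eq:self} and \eqref{eq:noloss},
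\[
i(\mu'',\mu'')=i(\mu,\mu)-i(L_a,L_a)=0 .
\]
So $\mu''$ is a measured lamination, and $\mu\in\Mix_W(S)$.
\end{proof}

\section{Compactification of Hitchin components}

In this last section we apply Theorem \ref{A} to the family $\mathcal M(S)$. We use the following observation. A \emph{flat mixed structure} is one whose metric part is a Euclidean cone metric.

\begin{lem}\label{lem:notflat}
No flat mixed structure has the length spectrum of a smooth nonpositively curved metric on $S$.
\end{lem}

\begin{proof}
The length spectrum of a smooth metric is bounded below by a multiple of $\ell_\sigma$. A current with this length spectrum therefore has positive intersection with every nonzero current. On the other hand, $L_a+\lambda$ has zero intersection with $\partial S'$ when $\emptyset\neq S'\neq S$, and with $\lambda$ when $S'=\emptyset$. So $S'=S$, and $m_a$ is a flat metric with cone angles greater than $2\pi$. The length spectrum distinguishes such metrics from smooth nonpositively curved ones \cite{Fra,Con}.
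\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The family $\mathcal M(S)$ realizes every point of every $\B(X)$, so its boundary is $\PMix_W(S)$ by Theorem \ref{A}. Together with Proposition \ref{prop:proper}, this gives the first assertion of (1).

To compactify $\mathcal M(S)$, take the closure of the graph of $f\mapsto L_f$ in the product of the one-point compactification of $\mathcal M(S)$ with $\overline{\Curr}(S)$. Since the map is proper, the points added are exactly those of $\PMix_W(S)$. The construction commutes with the action of the mapping class group.

For (2), suppose $L_f=cL_{f'}$. By Lemma \ref{lem:toda} and Otal's theorem \cite{Ota}, the metrics $g_f$ and $c^2g_{f'}$ are isotopic. So the two surfaces lie over the same point of $\mathcal T(S)$. By Proposition \ref{prop:scale}, $c=1$ and $q'=e^{i\theta}q$ for a constant $\theta$. Conversely, \eqref{eq:toda} is unchanged when $q$ is multiplied by $e^{i\theta}$, and so is the induced metric. Thus $\Ind^{\mathrm{Hit}}_G(S)\cong\mathcal M(S)/\mathbb S^1$ maps continuously and injectively to $\PCurr(S)$.

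In rank two, homogeneity of $\nu$ shows that $m_a$ is a constant multiple of the flat metric $|q|^{2/d_2}$. By Lemma \ref{lem:notflat}, the image of $\Ind^{\mathrm{Hit}}_G(S)$ is disjoint from $\PMix_W(S)$. By Proposition \ref{prop:proper} and Theorem \ref{A}, the divergent sequences of $\mathcal M(S)$ accumulate exactly on $\PMix_W(S)$. Hence the map is a homeomorphism onto its image, and the closure is as stated.
\end{proof}

\begin{rem}
Flat mixed structures do not suffice in higher rank. Suppose $X$ admits a conformal minimal immersion $F$ into a flat torus $\mathfrak a/\Lambda$. Then $a=p(\partial F)$ lies in $\B(X)$, and $m_a$ is the metric induced by $F$, which is smooth and nonpositively curved. By Theorem \ref{A}, $[L_a]$ is a boundary point, and by Lemma \ref{lem:notflat} it is not a flat mixed structure. For $r\geq3$, the triply periodic Schwarz surface gives an example of genus three.

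For $r\geq4$ there are examples on every $X$. Take holomorphic $1$-forms $\omega,\omega'$ without common zeros, and let $\xi=(\omega,i\omega,\omega',i\omega',0,\dots,0)$ in an orthonormal basis of $\mathfrak a$. The spectral metric of $p(\xi)$ is the smooth metric $4(|\omega|^2+|\omega'|^2)$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bar} D. Baraglia, \emph{Cyclic Higgs bundles and the affine Toda equations}, Geom. Dedicata 174 (2015).

\bibitem{Bon} F. Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem{BIPP1} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. Lond. Math. Soc. 123 (2021).

\bibitem{BIPP2} M. Burger, A. Iozzi, A. Parreau and M. B. Pozzetti, \emph{Weyl chamber length compactification of the $\PSL(2,\R)\times\PSL(2,\R)$ maximal character variety}, arXiv:2112.13624.

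\bibitem{Con} D. Constantine, \emph{Marked length spectrum rigidity in nonpositive curvature with singularities}, arXiv:1507.04970.

\bibitem{CFF} C. Croke, A. Fathi and J. Feldman, \emph{The marked length-spectrum of a surface of nonpositive curvature}, Topology 31 (1992).

\bibitem{DL1} S. Dai and Q. Li, \emph{On cyclic Higgs bundles}, arXiv:1710.10725.

\bibitem{DL2} S. Dai and Q. Li, \emph{Domination results in $n$-Fuchsian fibers in the moduli space of Higgs bundles}, arXiv:2005.13960.

\bibitem{DLR} M. Duchin, C. Leininger and K. Rafi, \emph{Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010).

\bibitem{Fra} J. Frazier, \emph{Length spectral rigidity of non-positively curved surfaces}, arXiv:1207.6157.

\bibitem{GPR} O. Garc\'ia-Prada, A. Pe\'on-Nieto and S. Ramanan, \emph{Higgs bundles for real groups and the Hitchin--Kostant--Rallis section}, Trans. Amer. Math. Soc. 370 (2018).

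\bibitem{GW10} O. Guichard and A. Wienhard, \emph{Topological invariants of Anosov representations}, J. Topol. 3 (2010).

\bibitem{GW12} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{Hit} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem{HK} J. Hubbard and S. Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. 98 (2014).

\bibitem{Ker} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem{Lab08} F. Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem{Lab17} F. Labourie, \emph{Cyclic surfaces and Hitchin components in rank 2}, Ann. of Math. 185 (2017).

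\bibitem{Mar} V. Markovi\'c, \emph{Non-uniqueness of minimal surfaces in a product of closed Riemann surfaces}, Geom. Funct. Anal. 32 (2022).

\bibitem{MOT} G. Martone, C. Ouyang and A. Tamburelli, \emph{A closed ball compactification of a maximal component via cores of trees}, arXiv:2110.06106.

\bibitem{Moc} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

\bibitem{Ota} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem{Ouy} C. Ouyang, \emph{High energy harmonic maps and degeneration of minimal surfaces}, arXiv:1910.06999.

\bibitem{OT1} C. Ouyang and A. Tamburelli, \emph{Limits of Blaschke metrics}, Duke Math. J. 170 (2021).

\bibitem{OT2} C. Ouyang and A. Tamburelli, \emph{Length spectrum compactification of the $\mathrm{SO}_0(2,3)$-Hitchin component}, Adv. Math. 420 (2023).

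\bibitem{Par} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem{Rei} C. Reid, \emph{Limits of convex projective surfaces and Finsler metrics}, J. Geom. Anal. 36 (2026).

\bibitem{SS1} N. Sagman and P. Smillie, \emph{Unstable minimal surfaces in symmetric spaces of non-compact type}, arXiv:2208.04885.

\bibitem{SS2} N. Sagman and P. Smillie, \emph{Local asymptotics for Hitchin's equations and high energy harmonic maps}, Math. Ann. 394 (2026); arXiv:2502.01395.

\bibitem{Sim88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Wol} M. Wolf, \emph{The Teichm\"uller theory of harmonic maps}, J. Differential Geom. 29 (1989).

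\end{thebibliography}

\end{document}
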